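\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mst}{mst}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp upper bound for the length of a traveling salesman path in the Heisenberg group and in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded subset of the Heisenberg group lies on a rectifiable curve as soon as the Carleson integral of the fourth power of its $\beta$-numbers is finite. This is the endpoint left open by Li and Schul, and it matches their necessary condition. In an arbitrary Carnot group, we characterize the powers for which such a statement holds by an inequality on the horizontal layer. We compute the best power for all groups of step two, all groups of rank two, and all free Carnot groups.
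\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Carnot group with Carnot-Carath\'eodory distance $d$ and Hausdorff dimension $Q$. The main example is the first Heisenberg group $\H$, where $Q=4$. For a set $E\subseteq G$, a closed ball $B$ and $p>1$, put
\[
\beta_E(B)=\inf_L\sup_{x\in E\cap B}\frac{d(x,L)}{\diam(B)},
\qquad
I_p(E)=\int_G\int_0^\infty\beta_E(B(x,t))^p\,\frac{dt}{t^Q}\,d\cH^Q(x).
\]
Here $L$ ranges over horizontal lines, and $\beta_E(B)=0$ if $E\cap B=\emptyset$. Let $\ell(E)\in[0,\infty]$ be the infimum of the lengths of curves that contain $E$. Our first result is the following.

\begin{maintheorem}\label{t:A}
There is a constant $C$ such that every $E\subseteq\H$ with $\diam(E)+I_4(E)<\infty$ lies on a rectifiable curve of length at most
\[
C\bigl(\diam(E)+I_4(E)\bigr).
\]
For each $p>4$ there is a compact set $E\subset\H$ with $I_p(E)<\infty$ that lies on no rectifiable curve.
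\end{maintheorem}

Li and Schul \cite{LS2} proved the length bound with any power $p<4$ in place of $4$, and asked whether it holds for $p=4$. They had shown in \cite{LS1} that $I_4(\Gamma)\le C\cH^1(\Gamma)$ for every rectifiable curve $\Gamma\subset\H$. Together with that result, Theorem \ref{t:A} gives
\begin{equation}\label{e:two-sided}
C^{-1}\ell(E)\le\diam(E)+I_4(E)\le C\ell(E)\qquad\text{for all }E\subseteq\H .
\end{equation}

In Euclidean space, \eqref{e:two-sided} holds with the power $2$, by the theorems of Jones \cite{Jo} and Okikiolu \cite{Ok}. In $\H$, Ferrari, Franchi and Pajot \cite{FFP} proved the upper bound for the length with the power $2$, and Juillet \cite{Ju} showed that $I_2$ can be infinite for a rectifiable curve. Chousionis, Li and Zimmerman \cite{CLZ} extended the necessary condition to Carnot groups. Li \cite{Li} then obtained a two-sided theorem in every Carnot group of step $s$, with the power $2s$, by replacing $\beta$ with a larger \emph{stratified} number that also measures the flatness of $E$ in quotients of $G$. In particular,
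\begin{equation}\label{e:Li}
\diam(E)+I_{2s}(E)\le C\ell(E)\qquad\text{for all }E\subseteq G .
\end{equation}
He also showed that the ordinary $\beta$-numbers admit no two-sided theorem in $\R^2\times\H$, and he recorded the case of $\H$ as open. F\"assler and Violo \cite{FV} found a similar obstruction in the higher Heisenberg groups. For Ahlfors regular sets in Heisenberg groups, criteria that involve the flatness of the horizontal projection appear in \cite{FPZ,CFZ}.

Our proof identifies the valid powers in every Carnot group. Let $V_1$ be the horizontal layer and write $\ad_XY=[X,Y]$. For unit vectors $X,X'\in V_1$ define
\[
\omega(X,X')=\max_{1\le j\le s}\bigl|\ad_X^{j-1}(X'-X)\bigr|^{1/j}.
\]

\begin{maintheorem}\label{t:B}
Let $G$ be a Carnot group and let $p>1$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every $E\subseteq G$ with $\diam(E)+I_p(E)<\infty$ lies on a rectifiable curve.
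\item[(ii)] There is a constant $C$ such that $\ell(E)\le C(\diam(E)+I_p(E))$ for all $E\subseteq G$.
\item[(iii)] There are a constant $K$ and a positively $1$-homogeneous function $F:V_1\to[0,\infty)$ such that $|U|\le F(U)\le K|U|$ for all $U\in V_1$ and
\begin{equation}\label{e:F}
F(aX)+F(a'X')\le F(aX+a'X')+K(a+a')\,\omega(X,X')^p
\end{equation}
for all unit vectors $X,X'\in V_1$ and all $a,a'>0$.
\end{enumerate}
\end{maintheorem}

We call $p$ \emph{admissible} if these conditions hold. In $\H$, the quantity $\omega(X,X')$ is comparable to $|X-X'|^{1/2}$, so the Euclidean norm satisfies \eqref{e:F} with $p=4$. In other groups, such as the Engel group, we use a different $F$. The \emph{rank} of $G$ is $\dim V_1$, and we always assume that it is at least two.

\begin{maintheorem}\label{t:C}
In each of the following cases, the admissible powers are exactly those in $(1,p_G]$.
\begin{enumerate}
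\item $G$ has step two. Here $p_G=2$ if two linearly independent horizontal vectors commute, and $p_G=4$ otherwise.
\item $G$ has rank two. Here $p_G=2\lambda$, where $\lambda$ is the largest integer such that $\ad_X^{\lambda-1}Y\ne0$ for some $X,Y\in V_1$.
\item $G$ is a free Carnot group of step $s$. Here $p_G=2s$.
\end{enumerate}
\end{maintheorem}

Whenever $p_G=2s$, \eqref{e:Li} turns Theorem \ref{t:C} into a two-sided theorem with the ordinary $\beta$-numbers. This covers all free Carnot groups and all model filiform groups. In the Engel group, for instance, $\ell(E)$ is comparable to $\diam(E)+I_6(E)$. The proofs of Theorems \ref{t:A}, \ref{t:B} and \ref{t:C} do not use any earlier traveling salesman theorem.

Let us describe the argument in $\H$. As explained in \cite{LS2}, the triangle inequality excess of three well separated points in a ball of radius $r$ can be of order $\beta^2r$, so a curvature inequality with the power $4$ is false. However, the approximating \emph{line} is more rigid than the points. If two horizontal lines pass within $br$ of three $r$-separated points, then their projections to the plane are within $O(b^2r)$ of each other near those points. We apply this to the best lines at consecutive scales around a point of $E$. It bounds the planar distance from the point to the first line by a sum of terms $\beta^2r$ over smaller scales. The sum stops at the first scale where $E$ is disconnected around the point. We measure length in the plane, where the Pythagorean theorem turns $\beta^2$ into $\beta^4$. The stopping scales cost a small multiple of $\ell(E)$, which is absorbed.

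Several ingredients have precedents. Charging an error to the gaps of $E$ is an idea from \cite{LS2}. Treating the projection separately is in the spirit of \cite{Li}. Our construction is a version of the one in \cite{Jo}, and the reserve that we keep at loose ends is called phantom length in \cite{BS}. We choose nets at random, by analogy with the random grids of \cite{NTV}. The function $F$ is obtained by the Bellman function method, as in \cite{Bu}, applied to zigzags related to the example of \cite{Ju}.

For the groups not covered by Theorem \ref{t:C}, we do not have a closed formula for the best power in \eqref{e:F}. Proposition \ref{p:bounds} gives algebraic bounds for it from both sides.

Section 2 fixes notation. Section 3 contains the lemmas on horizontal lines, and Section 4 combines them across scales. In Section 5 we build the curve, which proves (iii)$\Rightarrow$(ii). Section 6 completes the proof of Theorem \ref{t:B}, and Section 7 deduces Theorems \ref{t:C} and \ref{t:A}.

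\section{Preliminaries}

We identify $G$ with its Lie algebra $V_1\oplus\dots\oplus V_s$ through the exponential map. The product $g\cdot h$ is given by the Baker-Campbell-Hausdorff (BCH) formula. Thus the identity is $0$, the inverse of $g$ is $-g$, and the $j$-th power of $g$ is $jg$. We fix an inner product that makes the layers orthogonal, with norm $|\cdot|$, and we write $g_j$ for the component of $g$ in $V_j$. The notation $a\lesssim b$ means $a\le Cb$. The permitted dependence of $C$ is stated in each section, and here it is only on $G$.

We use the following standard facts. The metric $d$ is left-invariant, proper and geodesic. The dilation $\delta_c(g)=\sum c^jg_j$ is an automorphism that multiplies $d$ by $c$. The quantity $\|g\|=d(0,g)$ is comparable to $\max_j|g_j|^{1/j}$, and $d(g,h)\lesssim|g-h|^{1/s}$ on a fixed bounded set. The measure $\cH^Q(B(x,t))$ is a constant multiple of $t^Q$, so $G$ is doubling. The map $\pi(g)=g_1$ is a $1$-Lipschitz homomorphism onto $V_1$.

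The quantities $\ell(E)$ and $I_p(E)$ increase with $E$, are invariant under left translation, and are multiplied by $c$ under $\delta_c$. By the Arzel\`a-Ascoli theorem, $\ell(E)$ is the supremum of $\ell(E')$ over finite sets $E'\subseteq E$, and a shortest curve exists when $\ell(E)<\infty$. It is therefore enough to prove (ii) for finite sets.

For a finite set $E$, a \emph{$t$-component} is an equivalence class of points of $E$ that can be joined by chains in $E$ with steps at most $t$. Let $N(t)$ be the number of $t$-components and let $\mst(E)$ be the length of a minimal spanning tree of $E$. Kruskal's algorithm, and a walk around the tree, give
\begin{equation}\label{e:mst}
\mst(E)=\int_0^\infty(N(t)-1)\,dt,\qquad \diam(E)\le\mst(E),\qquad\ell(E)\le2\mst(E).
\end{equation}
A set is \emph{$r$-separated} if distinct points in it are at distance at least $r$.

A \emph{horizontal line} with direction $X\in V_1$, $|X|=1$, is a set $L=\{g\cdot tX:t\in\R\}$. This parametrization is an isometry. Define $t_L(x)\in\R$ and $h_L(x)\in V_1$ by
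\[
\pi(x)-\pi(g)=t_L(x)X+h_L(x),\qquad h_L(x)\perp X .
\]
The vector $h_L(x)$ does not depend on the choice of $g$ or on the sign of $X$. If $g\cdot\tau X$ is a point of $L$ nearest to $x$, then $|\tau-t_L(x)|\le d(x,L)$, because $\pi$ is $1$-Lipschitz. Hence
\begin{equation}\label{e:foot}
|h_L(x)|\le d(x,L),\qquad d(x,g\cdot t_L(x)X)\le2d(x,L),
\end{equation}
and
\begin{equation}\label{e:order}
|t_L(x)-t_L(y)|\le|\pi(x)-\pi(y)|\le d(x,y)\le|t_L(x)-t_L(y)|+2d(x,L)+2d(y,L).
\end{equation}

For $X\in V_1$ and $M>0$, define a norm on $V_1$ by
\[
|Y|_{X,M}=\max_{1\le j\le s}M^{-j}\bigl|\ad_X^{j-1}Y\bigr| .
\]
Then $\omega(X,X')\le M$ if and only if $|X'-X|_{X,M}\le1$. Also
\begin{equation}\label{e:scaleM}
\Lambda^{-s}|Y|_{X,M}\le|Y|_{X,\Lambda M}\le\Lambda^{-1}|Y|_{X,M}\qquad(\Lambda\ge1).
\end{equation}

Finally, since $\ad_X$ is a derivation, induction on the length of a bracket gives the following \emph{bracket rule}. An iterated bracket of $X$ and other vectors $Y,U,\dots$, in which at least one of the other vectors occurs, is a universal linear combination of iterated brackets of the vectors $\ad_X^iY,\ad_X^iU,\dots$, $i\ge0$. Each letter occurs in each of these terms as often as in the original bracket.

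\section{Lemmas: Nearby lines}

We first check that the norms $|\cdot|_{X,M}$ are stable under small changes of $X$.

\begin{lemma}\label{l:change}
There is $C_0=C_0(G)\ge1$ such that for all $X,Y,U\in V_1$ and $M>0$ with $|Y|_{X,M}\le1$,
\[
|U|_{X+Y,M}\le C_0|U|_{X,M}.
\]
\end{lemma}

\begin{proof}
By the bracket rule, $\ad_{X+Y}^{j-1}U$ is a universal combination of brackets of one vector $\ad_X^{i_0-1}U$ and some vectors $\ad_X^{i_l-1}Y$, where $i_0+i_1+\dots=j$. Each such bracket has norm $\lesssim M^j|U|_{X,M}$.
\end{proof}

\begin{lemma}\label{l:angle}
Let $|X|=1$, and let $Y,Y'\in V_1$ be orthogonal to $X$ with $|Y|_{X,M}\le1$ and $|Y'|_{X,M}\le1$. If $X_1$ and $X_2$ are the unit vectors along $X+Y$ and $X+Y'$, then $\omega(X_1,X_2)\le2C_0M$.
\end{lemma}

\begin{proof}
Both $X+Y$ and $X+Y'$ have norm at least $1$. Hence $|X_2-X_1|\le|Y'-Y|$, and for $j\ge2$,
\[
\ad_{X_1}^{j-1}(X_2-X_1)=\ad_{X_1}^{j-1}X_2=c_j\ad_{X+Y}^{j-1}(Y'-Y)\quad\text{with }0<c_j\le1 .
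\]
By Lemma \ref{l:change}, $|X_2-X_1|_{X_1,M}\le|Y'-Y|_{X+Y,M}\le2C_0$. Now use \eqref{e:scaleM}.
\end{proof}

The next lemma is the rigidity statement mentioned in the introduction. It is important that the constant $C_0$ in its conclusion does not depend on $\Lambda$.

\begin{lemma}\label{l:lines}
For every $\Lambda\ge1$ there is a constant $C(\Lambda)$ with the following property. Let $r>0$ and $0\le b\le\frac1{20}$, and let $L,L'$ be horizontal lines with directions $X,X'$. Suppose that $x_0,\dots,x_s$ are $s+1$ points that are $r$-separated and lie within $br$ of both lines, and that $\diam\{x,x_0,\dots,x_s\}\le\Lambda r$. Then for every $M>0$ with $M\ge C(\Lambda)b$,
\[
|h_{L'}(x)|_{X',M}\le C_0\bigl(|h_L(x)|_{X,M}+r\bigr).
\]
\end{lemma}

\begin{proof}
Implicit constants depend on $G$ and $\Lambda$. After a dilation and a translation, $r=1$, $L=\R X$ and $\|x_0\|\le b$. Choose $x_i'\in L'$ with $d(x_i,x_i')\le b$, and put $t_i=t_L(x_i')$. Then $d(x_i',L)\le2b$, so \eqref{e:order} gives $|t_i-t_j|\ge1-10b\ge\frac12$ for $i\ne j$. Also $|t_i|\le\Lambda+1$. In particular $t_L$ is not constant on $L'$, and we can write
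\[
L'=\{Z\cdot t(X+Y):t\in\R\},\qquad Y\in V_1,\quad Y\perp X,\quad Z_1\perp X .
\]
Let $W(t)=(-tX)\cdot Z\cdot t(X+Y)$. By \eqref{e:foot}, $\|W(t_i)\|\le4b$, so $|W_j(t_i)|\lesssim b^j$. By the BCH formula, $W_j(t)$ is a polynomial in $t$ of degree at most $j\le s$. Lagrange interpolation shows that all its coefficients are $O(b^j)$.

We claim that
\begin{equation}\label{e:rigid}
|\ad_X^{j-1}Y|+|\ad_X^{j-1}Z_1|\lesssim b^j\qquad(1\le j\le s).
\end{equation}
We have $W(t)=(e^{-t\ad_X}Z)\cdot(-tX)\cdot t(X+Y)$. The BCH formula and the bracket rule give
\[
W(t)=e^{-t\ad_X}Z+\sum_{j\ge1}\frac{t^j}{j!}(-\ad_X)^{j-1}Y+\mathcal R(t),
\]
where $\mathcal R(t)$ is a universal combination of brackets of two or more of the vectors $t^i\ad_X^{i-1}Y\in V_i$ and $t^{i-1}\ad_X^{i-1}Z_l\in V_{i+l-1}$. Each occurrence of $Z_l$ makes the power of $t$ fall short of the layer by $l$. Thus the coefficients of $t^j$ and $t^{j-1}$ in $W_j(t)$ are
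\[
\frac{(-\ad_X)^{j-1}Y}{j!}\qquad\text{and}\qquad\frac{(-\ad_X)^{j-1}Z_1}{(j-1)!},
\]
respectively, plus brackets of vectors $\ad_X^{i-1}Y$ and $\ad_X^{i-1}Z_1$ whose indices $i$ are less than $j$ and sum to $j$. Now \eqref{e:rigid} follows by induction on $j$.

Put $t=t_L(x)$, so that $|t|\le\Lambda+1$. If $C(\Lambda)$ is large, \eqref{e:rigid} gives $|Y|_{X,M}\le1$ and $|Z_1+tY|_{X,M}\le1$. The vector $h_{L'}(x)$ is the component orthogonal to $X'$ of
\[
U=\pi(x)-\pi\bigl(Z\cdot t(X+Y)\bigr)=h_L(x)-Z_1-tY .
\]
Taking this component does not increase $|\cdot|_{X',M}$, since $\ad_{X'}X'=0$. Moreover $X+Y=cX'$ with $|c|\ge1$. By Lemma \ref{l:change},
\[
|h_{L'}(x)|_{X',M}\le|U|_{X+Y,M}\le C_0|U|_{X,M}\le C_0\bigl(|h_L(x)|_{X,M}+1\bigr).\qedhere
\]
\end{proof}

\section{Main proposition}

In this section $E$ is a finite set with $\diam(E)=\frac12$. We fix $p>1$ and parameters $R\ge1$ and $\eta\in(0,1)$. Implicit constants may depend on $G$, $p$ and $R$, but \emph{not} on $\eta$ or $E$. Let $\alpha=\frac1{2s}$. Fix an integer $n\ge s+1$, depending only on $G$, so large that $\rho=\frac1{20n}$ satisfies
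\begin{equation}\label{e:rho}
20\rho^\alpha\le\tfrac12,\qquad2C_0\rho^{1/2}\le1 .
\end{equation}
Put $r_k=\rho^k$ for $k\ge0$.

For $y\in E$, choose a horizontal line $L_k(y)$ that minimizes $\max\{d(x,L):x\in E\cap B(y,Rr_k)\}$, and denote the minimum by $b_k(y)r_k$.

We say that $y$ is \emph{trapped} at level $k$ if its $r_{k+1}$-component is contained in $B(y,r_k/10)$, and \emph{free} at level $k$ otherwise. If $y$ is free, a chain with steps at most $r_{k+1}$ leads from $y$ to distance more than $r_k/10=2nr_{k+1}$. For each $0\le i<n$, this chain contains a point whose distance from $y$ lies in $[2ir_{k+1},(2i+1)r_{k+1}]$. So we may fix an $r_{k+1}$-separated set
\[
J_k(y)\subset E\cap B(y,r_k/10),\qquad\#J_k(y)=n .
\]
Define
\[
a_k(y)=\eta^{1-s}b_k(y)+\eta\mathbf 1_{\{y\text{ is trapped at level }k\}},
\qquad
\sigma_k=r_k\max_T\sum_{y\in T}a_k(y)^p,
\]
where $T$ ranges over the $\frac12r_k$-separated subsets of $E$.

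\begin{lemma}\label{l:sigma}
We have $\sum_{k\ge0}\sigma_k\lesssim\eta^{(1-s)p}I_p(E)+\eta^p\mst(E)$.
\end{lemma}

\begin{proof}
Let $T_k$ attain the maximum in $\sigma_k$. For $y\in T_k$ and
\[
(x,t)\in B(y,r_k/5)\times[2Rr_k,4Rr_k]
\]
we have $b_k(y)\le8R\beta_E(B(x,t))$. These regions are disjoint as $k$ and $y\in T_k$ vary, and each has measure comparable to $r_k$ with respect to $t^{-Q}dt\,d\cH^Q$. Hence $\sum_kr_k\sum_{y\in T_k}b_k(y)^p\lesssim I_p(E)$.

Distinct trapped points of $T_k$ lie in distinct $r_{k+1}$-components, so there are at most $N(r_{k+1})$ of them. Since $N$ is nonincreasing, \eqref{e:mst} gives
\[
\sum_kr_kN(r_{k+1})\lesssim\int_0^1N(t)\,dt=1+\mst(E)\le3\mst(E).\qedhere
\]
\end{proof}

We now construct nested nets. A net point is used at every later scale, so we do not want it to fall in a small region where $E$ is far from flat. A random choice takes care of this.

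Let $P_0$ consist of one point of $E$. Given a maximal $r_k$-separated subset $P_k$ of $E$, move each $y\in P_k$ as follows. If $y$ is trapped at level $k$, it stays in place. If it is free, it moves to a point of $J_k(y)$ chosen uniformly, independently of all other choices. The resulting points are $\frac45r_k$-separated. Extend them, by any fixed rule, to a maximal $r_{k+1}$-separated set $P_{k+1}$.

For large $k$, all points of $E$ are trapped. So each point of $P_k$ starts a trajectory that is eventually constant. Let $\Delta_k$ be the set of final positions of these trajectories. A trajectory moves a total distance of at most $r_k/9$ from level $k$ on. It follows that
\begin{equation}\label{e:nets}
\Delta_k\subseteq\Delta_{k+1}\subseteq E,\qquad\Delta_k\text{ is $\tfrac12r_k$-separated},\qquad d(x,\Delta_k)\le2r_k\quad(x\in E),
\end{equation}
and that each $v\in\Delta_k$ is the final position of exactly one trajectory $(v_i)_{i\ge k}$ with $v_i\in P_i$. We have $d(v,v_i)\le r_i/9$. (From now on, a subscript on a point of a net refers to its trajectory.) Let $k^*$ be the first $i\ge k$ such that $v_i$ is trapped at level $i$, and put
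\[
M_k(v)=\max_{k\le i\le k^*}\rho^{\alpha(i-k)}a_i(v_i).
\]
Thus $M_k(v)=a_k(v_k)\ge\eta$ if $v_k$ is trapped at level $k$. Otherwise
\begin{equation}\label{e:rec}
M_k(v)=\max\{a_k(v_k),\rho^\alpha M_{k+1}(v)\}.
\end{equation}

\begin{proposition}\label{p:main}
There are a constant $C_1=C_1(G)$ and an outcome of the random construction with the following properties.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{k\ge0}\sum_{v\in\Delta_k}M_k(v)^pr_k\lesssim\eta^{(1-s)p}I_p(E)+\eta^p\mst(E)$.
\item[(b)] Let $v\in\Delta_k$ and $x\in\Delta_{k+1}\cap B(v,Rr_k/2)$, and let $X$ be the direction of $L=L_k(v_k)$. If $M>0$ and $M\ge C_1\max\{a_k(v_k),M_{k+1}(x)\}$, then
\[
|h_L(x)|_{X,M}\le2C_0r_k .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Fix $k\le i$ and condition on $P_k$. Consider the sequences $(y^k,\dots,y^i)$ such that $y^k\in P_k$ and, for $k\le l<i$, the point $y^l$ is free at level $l$ and $y^{l+1}\in J_l(y^l)$. Each of them is the beginning of a trajectory with probability $n^{-(i-k)}$.

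If two such sequences first differ at index $l$, then their entries at that index are at least $r_l$ apart. Their last entries are therefore at least $\frac79r_l\ge\frac12r_i$ apart. So the last entries are distinct and form a set allowed in the definition of $\sigma_i$. Bounding the maximum in $M_k(v)^p$ by a sum, we get
\[
\mathbb E\sum_{v\in\Delta_k}M_k(v)^pr_k
\le\sum_{i\ge k}\rho^{\alpha p(i-k)}n^{-(i-k)}\frac{r_k}{r_i}\,\sigma_i
=\sum_{i\ge k}(20\rho^{\alpha p})^{i-k}\sigma_i .
\]
By \eqref{e:rho}, the sum over $k$ is at most $2\sum_i\sigma_i$. Lemma \ref{l:sigma} now shows that some outcome satisfies (a).

(b) This holds for every outcome. We use induction on the number of consecutive levels $i=k+1,k+2,\dots$ at which $x_i$ is free. Put $b=b_k(v_k)$. Note that
\begin{equation}\label{e:incl}
x\in B(x_{k+1},Rr_{k+1})\subset B(v_k,Rr_k).
\end{equation}

Suppose first that $b>\rho^2/20$, or that $x_{k+1}$ is trapped at level $k+1$. In the first case $b^{1/s}\lesssim b\le a_k(v_k)$. In the second,
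\[
b^{1/s}\le\eta+\eta^{1-s}b\le M_{k+1}(x)+a_k(v_k).
\]
In either case, taking $C_1$ large makes $M$ at least a large multiple of $\max\{b,b^{1/s}\}$. Since $|h_L(x)|\le br_k$ by \eqref{e:foot}, we get $|h_L(x)|_{X,M}\le r_k$. This includes the base of the induction.

Now suppose that $b\le\rho^2/20$ and that $x_{k+1}$ is free at level $k+1$. Let $\tilde X$ be the direction of $\tilde L=L_{k+1}(x_{k+1})$. By \eqref{e:rec},
\[
\rho^{-\alpha}M\ge C_1\max\{a_{k+1}(x_{k+1}),M_{k+2}(x)\}.
\]
So the induction hypothesis applies at level $k+1$, with both points equal to $x$ and with $\rho^{-\alpha}M$ in place of $M$. With \eqref{e:scaleM} and \eqref{e:rho}, it gives
\[
|h_{\tilde L}(x)|_{\tilde X,M}\le\rho^{-\alpha s}\cdot2C_0r_{k+1}=2C_0\rho^{1/2}r_k\le r_k .
\]
By \eqref{e:incl} and the minimality of $\tilde L$, the points of $J_{k+1}(x_{k+1})$ lie within $br_k$ of both $L$ and $\tilde L$. There are at least $s+1$ of them and they are $r_{k+2}$-separated. Together with $x$ they form a set of diameter at most $r_{k+1}$. Apply Lemma \ref{l:lines} with $r=r_{k+2}$, $\Lambda=1/\rho$, and $b/\rho^2$ in place of $b$. If $C_1\ge C(1/\rho)/\rho^2$, it yields
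\[
|h_L(x)|_{X,M}\le C_0\bigl(|h_{\tilde L}(x)|_{\tilde X,M}+r_{k+2}\bigr)\le2C_0r_k .\qedhere
\]
\end{proof}

\section{The construction and its length}

We prove that (iii) implies (ii). Let $F$ and $K$ be as in (iii). We may assume that $E$ is finite and $\diam(E)=\frac12$. Put
\[
A=24K+4,\qquad R=4A,\qquad\varepsilon=\rho/32,
\]
and take the nets given by Proposition \ref{p:main}. The parameter $\eta$ is chosen last. Implicit constants may depend on $G$, $p$ and $K$, but not on $\eta$ or $E$.

The \emph{weight} of an ordered pair of points is $w(x,y)=F(\pi(y)-\pi(x))$. We say that $y$ is \emph{between} $x$ and $z$ if $d(x,z)>\max\{d(x,y),d(y,z)\}$.

Fix a level $k$. Call $v\in\Delta_k$ \emph{good} if $b_k(v_k)\le\varepsilon$, and \emph{bad} otherwise. Put
\[
S(v)=\Delta_{k+1}\cap B(v,2Ar_k),\qquad e_k(v)=r_k\Bigl(M_k(v)^p+\sum_{x\in S(v)}M_{k+1}(x)^p\Bigr).
\]
By doubling, $\#S(v)\lesssim1$, and each point lies in $S(v)$ for boundedly many $v\in\Delta_k$. Proposition \ref{p:main}(a) therefore gives
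\begin{equation}\label{e:sum-e}
\sum_{k\ge0}\sum_{v\in\Delta_k}e_k(v)\lesssim\eta^{(1-s)p}I_p(E)+\eta^p\mst(E).
\end{equation}
If $v$ is bad, then $M_k(v)>\varepsilon$, so $r_k\lesssim e_k(v)$.

\begin{lemma}\label{l:good}
Let $v\in\Delta_k$ be good. Put $L=L_k(v_k)$ and $t=t_L$, and let $x,y,z\in S(v)$ be distinct.
\begin{enumerate}
\item[(a)] We have $|t(x)-t(y)|\ge\frac38r_{k+1}$, $d(x,y)\le\frac43|t(x)-t(y)|$, and $\frac12d(x,y)\le w(x,y)\le Kd(x,y)$.
\item[(b)] The point $y$ is between $x$ and $z$ if and only if $t(y)$ lies between $t(x)$ and $t(z)$.
\item[(c)] If $y$ is between $x$ and $z$, then $w(x,y)+w(y,z)-w(x,z)\lesssim e_k(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:order}, $d(x,y)$ exceeds $|t(x)-t(y)|$ by at most $4\varepsilon r_k=\frac18r_{k+1}$. Also $d(x,y)\ge\frac12r_{k+1}$. This gives (a). If $t(x)<t(y)<t(z)$, then
\[
d(x,z)\ge t(z)-t(x)\ge d(x,y)-\tfrac18r_{k+1}+\tfrac38r_{k+1}>d(x,y),
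\]
and likewise $d(x,z)>d(y,z)$. At most one of three points is between the other two, so (b) follows.

For (c), orient the direction $X$ of $L$ so that $a=t(y)-t(x)$ and $a'=t(z)-t(y)$ are positive. Then
\[
\pi(y)-\pi(x)=a(X+Y),\qquad\pi(z)-\pi(y)=a'(X+Y'),
\]
where $Y=(h_L(y)-h_L(x))/a$ and $Y'=(h_L(z)-h_L(y))/a'$. Let $M$ be any number larger than
\[
C_1\max\{M_k(v),M_{k+1}(x),M_{k+1}(y),M_{k+1}(z)\}.
\]
Proposition \ref{p:main}(b) and part (a) give $|Y|_{X,M}+|Y'|_{X,M}\lesssim1$. By \eqref{e:scaleM} and Lemma \ref{l:angle}, the unit vectors along $X+Y$ and $X+Y'$ satisfy $\omega\lesssim M$. So \eqref{e:F} bounds the left side of (c) by $Cr_kM^p$. Taking the infimum over $M$ finishes the proof.
\end{proof}

Thus, for good $v$, the set $S(v)$ carries two opposite linear orders that describe betweenness. We call them its \emph{natural orders}.

Assign each point of $\Delta_{k+1}$ to a nearest point of $\Delta_k$. The \emph{cell} $C(v)$ is the set of points assigned to $v$. By \eqref{e:nets}, $v\in C(v)\subset B(v,2r_k)$.

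\begin{lemma}\label{l:cell}
If $v$ is good, then $C(v)$ is an interval in the natural orders of $S(v)$.
\end{lemma}

\begin{proof}
Suppose that $v<u'<u$ in a natural order, with $u\in C(v)$, $u'\in C(v')$ and $v'\ne v$. Then $d(v,v')\le2d(v,u')\le4r_k$, so $v'\in S(v)$. If $v'<v$, then $d(u',v')>d(u',v)$, which is impossible. If $v<v'\le u$, then $d(u,v')<d(u,v)$. If $v'>u$, then $d(u,v')<d(u',v')\le d(u',v)<d(u,v)$. The last two cases contradict $u\in C(v)$.
\end{proof}

A \emph{string} of level $k$ is a nonempty finite sequence of distinct points of $\Delta_k$ in which consecutive points are at distance at most $Ar_k$ and every interior point is between its two neighbors. Its \emph{edges} are the ordered pairs of consecutive points. We shall partition each $\Delta_k$ into strings. Let $\nu_k$ be the number of strings and let $w_k$ be the total weight of their edges. Put
\[
\Phi_k=w_k+\tfrac A2r_k\nu_k .
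\]
At level $0$ there is one string, consisting of one point, so $\Phi_0=A/2$. We pass from level $k$ to level $k+1$ in three steps. Let $\kappa_k$ be the number of bad points of $\Delta_k$.

\smallskip
{\bf Step 1: Bad points.} Delete all edges at bad points. For each bad $v$, make every point of $C(v)$ a string by itself. This creates $O(\kappa_k)$ strings of weight zero. At most $\nu_k+2\kappa_k$ strings of good points remain, and their total weight is at most $w_k$.

\smallskip
{\bf Step 2: Refinement.} Let $(v^0,\dots,v^m)$ be a string of good points. Give $S(v^i)$ a natural order in which $v^{i-1}<v^i<v^{i+1}$, omitting neighbors that do not exist. List each $C(v^i)$ in this order, and concatenate the lists.

The set $C(v^i)\cup C(v^{i+1})$ lies in both $S(v^i)$ and $S(v^{i+1})$. On this set, the two chosen orders describe the same betweenness relation and both have $v^i<v^{i+1}$. They therefore agree. By Lemma \ref{l:cell}, all of $C(v^i)$ precedes all of $C(v^{i+1})$. It follows that the lists of $C(v^{i-1})$, $C(v^i)$ and $C(v^{i+1})$ together form an increasing sequence in $S(v^i)$. Hence every interior point of the new sequence is between its neighbors.

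The part of the new sequence from $v^i$ to $v^{i+1}$ is monotone in $S(v^i)$ and has boundedly many points. Removing its interior points one at a time and using Lemma \ref{l:good}(c), we see that its weight is at most $w(v^i,v^{i+1})+Ce_k(v^i)$. The part before $v^0$ is monotone in $C(v^0)$. By Lemma \ref{l:good}(a), its weight is at most $K\cdot\frac43\cdot2r_k\le3Kr_k$. The same bound holds for the part after $v^m$.

Since $\kappa_kr_k\lesssim\sum_ve_k(v)$, after Steps 1 and 2 we have $\nu'$ sequences of total weight $w'$, where
\[
\nu'\le\nu_k+C\kappa_k,\qquad w'\le w_k+6Kr_k\nu_k+C\sum_{v\in\Delta_k}e_k(v).
\]

\smallskip
{\bf Step 3: Long edges.} Delete every edge $(x,y)$ with $d(x,y)>Ar_{k+1}$. What remains is a partition of $\Delta_{k+1}$ into strings of level $k+1$. Each deletion adds one sequence and, by Lemma \ref{l:good}(a), removes weight at least $\frac A2r_{k+1}$. Hence $\Phi_{k+1}\le w'+\frac A2r_{k+1}\nu'$.

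\smallskip
Our choice of $A$ gives $\frac A2(1-\rho)-6K\ge1$. The three steps therefore yield
\[
\Phi_{k+1}\le\Phi_k-r_k\nu_k+C\sum_{v\in\Delta_k}e_k(v).
\]
As $\Phi_k\ge0$, summing over $k$ gives
\[
\sum_{k\ge0}r_k\nu_k\le\frac A2+C\sum_{k\ge0}\sum_{v\in\Delta_k}e_k(v).
\]
Every point of $E$ is within $2r_k$ of a string of level $k$, so $N(t)\le\nu_k$ for $t\ge Ar_k$. Also $N(t)=1$ for $t\ge A$. By \eqref{e:mst} and \eqref{e:sum-e},
\[
\mst(E)\le\sum_{k\ge1}Ar_{k-1}\nu_k\le C\bigl(1+\eta^{(1-s)p}I_p(E)+\eta^p\mst(E)\bigr),
\]
with $C$ independent of $\eta$. Choose $\eta$ so that $C\eta^p\le\frac12$. Since $\mst(E)$ is finite, the last term can be absorbed, and
\[
\ell(E)\le2\mst(E)\lesssim\diam(E)+I_p(E).
\]
This proves (iii)$\Rightarrow$(ii). \qed

\section{The converse: Zigzags}

In this section implicit constants depend on $G$ and $p$. The implication (ii)$\Rightarrow$(i) is immediate. For the reverse implication we prove slightly more.

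\begin{lemma}\label{l:qual}
If (ii) fails, then there is a compact set $E$ with $I_p(E)<\infty$ and $\ell(E)=\infty$.
\end{lemma}

\begin{proof}
Fix a unit vector $X\in V_1$. Since (ii) fails for finite sets, dilations and translations give finite sets $E_j$, $j\ge2$, with
\[
2^{-j}X\in E_j,\qquad\diam(E_j)+I_p(E_j)=8^{-j},\qquad\ell(E_j)\ge j .
\]
The set $E=\{0\}\cup\bigcup_jE_j$ is compact and $\ell(E)=\infty$. The distance from $E_j$ to the rest of $E$ is at least $2^{-j-2}$. So if $B(x,t)$ meets two of the pieces $\{0\},E_2,E_3,\dots$, then $\|x\|\lesssim t$. Such balls contribute at most $C\int_0^\infty\min\{1,1/t\}^p\,dt<\infty$ to $I_p(E)$. The other balls contribute at most $\sum_jI_p(E_j)<\infty$.
\end{proof}

It remains to prove (ii)$\Rightarrow$(iii). A \emph{segment} with displacement $T\in V_1\setminus\{0\}$ is a set $\{g\cdot tT:0\le t\le1\}$. A \emph{splitting} of $T$ is a pair of nonzero vectors $U,V\in V_1$ with $U+V=T$ whose directions $X_1=U/|U|$ and $X_2=V/|V|$ satisfy $|X_1-X_2|\le\frac12$. Its \emph{cost} is
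\[
c(U,V)=(|U|+|V|)\,\omega(X_1,X_2)^p .
\]
Given a segment and a splitting of its displacement, the \emph{zigzag} $Z_q$ is the path that starts at $g$ and follows $2q$ segments with displacements $U/q,V/q,U/q,V/q,\dots$.

\begin{lemma}\label{l:zigzag}
The path $Z_q$ is injective and satisfies $I_p(Z_q)\lesssim c(U,V)$. As $q\to\infty$, it converges to the original segment in the Hausdorff distance.
\end{lemma}

\begin{proof}
Write $\omega=\omega(X_1,X_2)$. If $\omega=0$, then $Z_q$ is the original segment, so assume $\omega>0$. Dilate so that $|U|+|V|=q$, and put $X=T/q$ and $Y=X_2-X_1$. Then $Z_q=z([0,q])$, where $z:\R\to G$ is a unit speed horizontal curve with left-invariant velocity $X+u(\tau)Y$. Here $u$ is $1$-periodic, has mean zero, and satisfies $|u|\le1$. Since $X-X_1$ is a multiple of $Y$ by a number in $[0,1]$, Lemma \ref{l:change} gives $|Y|_{X,\omega}\le C_0$. We claim that
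\begin{equation}\label{e:drift}
d\bigl(z(a+\tau),z(a)\cdot\tau X\bigr)\lesssim\omega\min\{\tau,\tau^{1-1/s}\}\qquad(a\in\R,\ \tau>0).
\end{equation}

Consider the free Carnot group of step $s$ with generators $\bX,\bY$, and a curve $\bz$ in it with velocity $\bX+u\bY$. Put
\[
\bg=(-\tau\bX)\cdot\bz(a)^{-1}\cdot\bz(a+\tau).
\]
The triangle inequality gives $\|\bg\|\lesssim\tau$. For $\tau\ge1$, let $j=\lfloor\tau\rfloor$ and $\bh=\bz(a)^{-1}\cdot\bz(a+1)$. The element $\bh$ is bounded and its first layer is $\bX$. By periodicity, $\bz(a)^{-1}\cdot\bz(a+j)=j\bh$. Since $|\delta_{1/j}(j\bh)-\bX|\lesssim1/j$, we have $d(j\bh,j\bX)\lesssim j^{1-1/s}$. Replacing $j$ by $\tau$ changes this distance by $O(1)$. Thus $\|\bg\|\lesssim\min\{\tau,\tau^{1-1/s}\}$ for all $\tau>0$.

The element $\bg$ has no $\bX$-component. By the bracket rule, its $l$-th layer is a combination, with coefficients $O(\|\bg\|^l)$, of fixed brackets of vectors $\ad_{\bX}^{i-1}\bY$ whose indices $i$ sum to $l$. The homomorphism defined by $\bX\mapsto X$, $\bY\mapsto Y$ sends these brackets to vectors of norm $O(\omega^l)$. It sends $\bg$ to $(-\tau X)\cdot z(a)^{-1}\cdot z(a+\tau)$. This proves \eqref{e:drift}.

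After undoing the dilation, \eqref{e:drift} shows that the Hausdorff distance from $Z_q$ to the segment tends to zero. The function $\langle\pi(z(\tau)),X\rangle$ increases at rate at least $\langle X_1,X_2\rangle\ge\frac78$. So $z$ is injective, and the parameters of the points of $Z_q$ in a ball $B(x,t)$ lie in an interval of length $O(t)$. We use \eqref{e:drift} to estimate $\beta=\beta_{Z_q}(B(x,t))$ in three ranges.
\begin{itemize}
\item If $t\le1$, then $\beta\lesssim\omega$, and $\beta=0$ unless $x$ is within $O(t)$ of a corner of $Z_q$. Such points $x$ have measure $O(qt^Q)$.
\item If $1\le t\le q$, then $\beta\lesssim\omega t^{-1/s}$, and $\beta=0$ outside a set of measure $O(qt^{Q-1})$.
\item If $t\ge q$, then $\beta\lesssim\omega q/t$, and $\beta=0$ outside a set of measure $O(t^Q)$.
\end{itemize}
Therefore
\[
I_p(Z_q)\lesssim\omega^p\Bigl(q+q\int_1^qt^{-1-p/s}\,dt+\int_q^\infty(q/t)^p\,dt\Bigr)\lesssim\omega^pq=c(U,V).\qedhere
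\]
\end{proof}

Let $\cD$ be the class of finite unions of pairwise disjoint segments.

\begin{lemma}\label{l:replace}
Let $E\in\cD$ have segments with displacements $T_i$, and let $(U_i,V_i)$ be a splitting of $T_i$. Let $E_q$ be the union of the corresponding zigzags. Then for large $q$ these zigzags are disjoint, $\diam(E_q)\to\diam(E)$, and
\[
\limsup_{q\to\infty}I_p(E_q)\le I_p(E)+C_2\sum_ic(U_i,V_i),\qquad C_2=C_2(G,p).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:zigzag}, $E_q\to E$ in the Hausdorff distance. There is $t_0>0$ such that, for large $q$, a ball of radius at most $t_0$ meets at most one zigzag. These radii contribute at most $C_2\sum_ic(U_i,V_i)$ to $I_p(E_q)$.

For a closed ball $B$, every limit of points of $E_q\cap B$ lies in $E\cap B$. Hence $\limsup_q\beta_{E_q}(B)\le\beta_E(B)$. Moreover, there is $D$ independent of $q$ such that $\beta_{E_q}(B(x,t))\le D/t$, and such that this number vanishes when $\|x\|>t+D$. Since $p>1$, this gives an integrable majorant on $\{t>t_0\}$. By the reverse Fatou lemma, the upper limit of the contribution of these radii is at most $I_p(E)$.
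\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)]
Let $C_3$ be the constant in (ii). Define $F_0(T)=|T|$ and
\[
F_{j+1}(T)=\sup\bigl\{F_j(U)+F_j(V)-C_2C_3\,c(U,V):(U,V)\text{ is a splitting of }T\bigr\}.
\]
These functions are positively $1$-homogeneous. The splitting $U=V=T/2$ shows that they increase with $j$. We claim that for every $E\in\cD$, with displacements $T_i$,
\begin{equation}\label{e:bellman}
\sum_iF_j(T_i)\le C_3\bigl(\diam(E)+I_p(E)\bigr).
\end{equation}
For $j=0$, the left side equals $\cH^1(E)\le\ell(E)$, so this follows from (ii). Suppose that it holds for $j$, and choose splittings $(U_i,V_i)$. Shorten each segment of $E_q$ about its midpoint by the factor $1-1/q$. For large $q$, the result is a subset of $E_q$ that belongs to $\cD$. Applying \eqref{e:bellman} to it gives
\[
\Bigl(1-\frac1q\Bigr)\sum_i\bigl(F_j(U_i)+F_j(V_i)\bigr)\le C_3\bigl(\diam(E_q)+I_p(E_q)\bigr).
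\]
Let $q\to\infty$, use Lemma \ref{l:replace}, and take the supremum over the splittings. This proves \eqref{e:bellman} for $j+1$.

A single segment has $I_p=0$, so \eqref{e:bellman} gives $F_j(T)\le C_3|T|$. Let $F=\lim_jF_j$ and $F(0)=0$. Then $|T|\le F(T)\le C_3|T|$, and
\[
F(U)+F(V)\le F(U+V)+C_2C_3\,c(U,V)
\]
for every splitting. This is \eqref{e:F} when $|X-X'|\le\frac12$. In the remaining case $\omega(X,X')>\frac12$, and \eqref{e:F} holds for $K\ge2^pC_3$.
\end{proof}

This completes the proof of Theorem \ref{t:B}.

\section{The best power}

Since $\beta_E\le1$, every power in $(1,p]$ is admissible when $p$ is. For an integer $m\ge1$, let $D_m$ be the set of unit vectors $X\in V_1$ such that $\ad_X^{m-1}Y=0$ for some nonzero $Y\in V_1$ orthogonal to $X$. Note that $D_1$ is empty.

\begin{proposition}\label{p:bounds}
Let $1\le m\le s$.
\begin{enumerate}
\item[(a)] If $D_m$ is finite, then $2m$ is admissible.
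\item[(b)] Suppose that there is a nonzero subspace $\Pi\subseteq V_1$ such that every nonzero $X\in\Pi$ satisfies $\ad_X^mY=0$ for some $Y\in\Pi$ linearly independent of $X$. Then no $p>2m$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For a small $\theta>0$, choose a smooth positive function on the unit sphere of $V_1$ that equals $\langle\cdot,X_0\rangle$ within distance $2\theta$ of each $X_0\in D_m$. Extend it $1$-homogeneously, and multiply it by a constant, to obtain $F\ge|\cdot|$. If $D_m$ is empty, we can take $F=|\cdot|$. We verify \eqref{e:F} with $p=2m$.

If $|X-X'|>\theta$, then $\omega(X,X')>\theta$, and \eqref{e:F} holds for large $K$. So let $|X-X'|\le\theta$. If $X$ is within $\theta$ of $D_m$, then $X$ and $X'$ lie in a convex cone on which $F$ is linear, and \eqref{e:F} is immediate.

Otherwise, compactness gives $|Y|\lesssim|\ad_X^{m-1}Y|$ for all $Y\perp X$, uniformly in $X$. Taking $Y$ to be the component of $X'$ orthogonal to $X$, we get
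\[
|X-X'|\le2|Y|\lesssim|\ad_X^{m-1}Y|\le\omega(X,X')^m .
\]
By homogeneity and Taylor's theorem,
\[
F(aX)+F(a'X')-F(aX+a'X')\lesssim(a+a')|X-X'|^2\lesssim(a+a')\,\omega(X,X')^{2m}.
\]

(b) Suppose that $F$ satisfies (iii), and let $\mu\ge1$ be the infimum of $F$ on the unit sphere of $\Pi$. For a unit vector $X\in\Pi$, the hypothesis gives a unit vector $Y\in\Pi$ with $Y\perp X$ and $\ad_X^mY=0$. For $0<\theta\le1$ we then have $|\theta Y|_{X,M}\le1$ with $M=C\theta^{1/m}$. Apply Lemma \ref{l:angle} and \eqref{e:F} to the vectors $\frac12(X\pm\theta Y)$. This gives
\[
\mu\sqrt{1+\theta^2}\le F\bigl(\tfrac12(X+\theta Y)\bigr)+F\bigl(\tfrac12(X-\theta Y)\bigr)\le F(X)+C\theta^{p/m},
\]
with $C$ independent of $X$ and $\theta$. Taking the infimum over $X$, we obtain $\sqrt{1+\theta^2}-1\le C\theta^{p/m}$. Letting $\theta\to0$ shows that $p\le2m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
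(1) If two linearly independent horizontal vectors commute, apply Proposition \ref{p:bounds} with $m=1$, taking $\Pi$ to be their span. Otherwise $D_2$ is empty, and we apply it with $m=2$ and $\Pi=V_1$.

(2) Let $X^\perp$ denote the rotation of $X\in V_1$ by a right angle. By the definition of $\lambda$, the homogeneous polynomial map $X\mapsto\ad_X^{\lambda-1}X^\perp$ is not identically zero. It therefore has finitely many zeros on the unit circle, so $D_\lambda$ is finite. Also $\ad_X^\lambda Y=0$ for all $X,Y\in V_1$. Apply Proposition \ref{p:bounds} with $m=\lambda$ and $\Pi=V_1$.

(3) Two linearly independent horizontal vectors $X,Y$ extend to a set of free generators, so $\ad_X^{s-1}Y\ne0$. Thus $D_s$ is empty. Apply Proposition \ref{p:bounds} with $m=s$ and $\Pi=V_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
The group $\H$ has rank two and $\lambda=2$, so its admissible powers are those in $(1,4]$. The length bound is statement (ii) for $p=4$. For $p>4$, statement (ii) fails, and Lemma \ref{l:qual} provides the required compact set.
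\end{proof}

\end{document}
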